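# Ends of embedded constant mean curvature hypersurfaces in higher dimensions

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

### 1.1

The global theory of constant mean curvature surfaces rests on a description of their ends. Let $E\subset\mathbb R^3$ be a properly embedded surface, diffeomorphic to $S^1\times[0,\infty)$, with nonzero constant mean curvature. Theorems of Meeks [11] and of Korevaar, Kusner and Solomon [6] state that

(A) $E$ lies in a solid half-cylinder;

(B) $E$ has bounded second fundamental form and converges exponentially to a Delaunay surface.

The moduli space theory of [7], for example, is built on (B).

Much less is known for hypersurfaces of $\mathbb R^{n+1}$, $n\ge3$. Breiner and Kapouleas [2], extending [4], constructed many examples with Delaunay ends. Bérard, de Lima and Rossman [1] and Jleli [3] studied index growth and moduli spaces, taking Delaunay asymptotics as a hypothesis. The reflection arguments of [6] and [5] work in every dimension. However, the proof of convergence takes smooth limits of translates of $E$, and the curvature estimate used for this in [6] is two-dimensional.

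This leaves the question whether a cylindrically bounded end $S^{n-1}\times[0,\infty)$ must be asymptotically Delaunay. We show that the answer is negative for every $n\ge 3$, even for ends of linear volume growth.

Let $H$ denote the sum of the principal curvatures and $A$ the second fundamental form. Put $m=n-1$ and write points of $\mathbb R^{n+1}$ as $(t,x,y)\in\mathbb R\times\mathbb R\times\mathbb R^m$. The cylinders
$$C_\pm=\{(x\mp1)^2+|y|^2=1\}$$
have $H=m$ and are tangent along the $t$-axis. Let $\mathcal K\subset\mathbb R\times\mathbb R^m$ be the catenoid
$$|x|=k(|y|),\qquad k(r)=\int_1^r(\lambda^{2m-2}-1)^{-1/2}\,d\lambda .$$

**Theorem 1.1.** *For every $n\ge3$ there is a smooth properly embedded hypersurface $E\subset\mathbb R^{n+1}$, diffeomorphic to $S^{n-1}\times[0,\infty)$, with $H\equiv n-1$ and the following properties.*

(i) *$E$ lies in a solid half-cylinder, and $|E\cap B_R|/R\to2|S^{n-1}|$ as $R\to\infty$.*

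(ii) *As $\tau\to\infty$, the translates $E-\tau e_t$ converge to $C_+\cup C_-$, smoothly and with multiplicity one away from the $t$-axis.*

(iii) *The rescalings $(E-\tau e_t)/\epsilon(\tau)$ converge smoothly on compact sets to $\mathbb R\times\mathcal K$, where*
$$\epsilon(t)=\begin{cases}(1+o(1))\,t^{-21/16}e^{-2t},&n=3,\\ e^{-\sqrt{n+1}\,t},&n\ge4.\end{cases}\tag{1}$$

*In particular, $E$ has unbounded second fundamental form and is not asymptotic to any Delaunay hypersurface.*

**Remark 1.1.** Far out, the cross-sections of $E$ are dumbbells: two almost round spheres joined by a neck of radius about $\epsilon(t)$. The construction has no analogue for $n=2$, since there is no one-dimensional catenoid.

### 1.2

Statement (A) does extend to all dimensions under a growth condition.

**Theorem 1.2.** *Let $E\subset\mathbb R^{n+1}$, $n\ge2$, be a properly embedded hypersurface with nonzero constant mean curvature, diffeomorphic to $S\times[0,\infty)$ for a closed connected manifold $S$. If*
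$$\liminf_{R\to\infty}R^{-2}|E\cap B_R|=0,\tag{2}$$
*then $E$ lies in a solid half-cylinder.*

We say that a manifold has finite topology if it is the interior of a compact manifold with boundary.

**Corollary 1.1.** *Let $M\subset\mathbb R^{n+1}$ be a connected, noncompact, properly embedded hypersurface without boundary, with finite topology and nonzero constant mean curvature. If $M$ satisfies (2), then it has at least two ends. If it has exactly two, it is a Delaunay hypersurface.*

**Example 1.1.** For $n\ge3$, the hypersurface $S^{n-2}\times\mathbb R^2$ has quadratic volume growth and one end, which is not cylindrically bounded. So the growth order in (2) is optimal.

Like (A) and (B), Theorem 1.1 concerns an end with compact boundary. We do not answer the following.

**Question 1.1.** Does an end with the limit in Theorem 1.1(ii) occur in a complete embedded constant mean curvature hypersurface without boundary?

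### 1.3 The method

Constant mean curvature surfaces which touch at a point can be joined by a small catenoid; see Mazzeo, Pacard and Pollack [10]. Here we join two cylinders along a ray, by a catenoid whose size tends to zero along the ray. The gap between the cylinders is opened by a decaying Jacobi field.

The main difficulty is that $\mathcal K$ is unstable. The neck therefore carries Jacobi fields which oscillate in $t$ with frequency of order $1/\epsilon$. Similar resonances occur in the work of Malchiodi and Montenegro [9] and of Mahmoudi, Mazzeo and Pacard [8]. From these papers we take the strategy of first solving the equation to high order and then using an inverse which loses a fixed power of $\epsilon$. Since $\epsilon$ here runs through all small values, resonant values cannot be excluded. We obtain the inverse from a weighted estimate instead.

Section 2 contains the proof of Theorem 1.1, and Section 3 the proofs of Theorem 1.2 and Corollary 1.1. The linear analysis on the cylinder is in Appendices A and B.

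## 2 Proof of Theorem 1.1

### 2.1

All hypersurfaces and functions below are *invariant*, that is, unchanged by orthogonal transformations of $y$ and by $x\mapsto-x$. They need only be defined for large $t$. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set $\zeta_T(t)=1-\chi(t-T+1)$.

Identify $C_+$ with $\mathbb R\times S^m$. Its cross-section and inner normal are
$$Y_C=(1-\cos\theta,\ \xi\sin\theta),\qquad \nu_C=(\cos\theta,\ -\xi\sin\theta),\qquad 0\le\theta\le\pi,\ \ \xi\in S^{m-1}.$$
Its Jacobi operator is $L_0=\partial_t^2+\Delta_{S^m}+m$. Let $P_\ell(\theta)$ be the zonal harmonic of degree $\ell$ with $P_\ell(0)=1$. Then
$$(\Delta_{S^m}+m)P_\ell=-\gamma_\ell^2P_\ell,\qquad\gamma_\ell^2=(\ell-1)(\ell+m).$$
We put $\gamma=\gamma_2=\sqrt{n+1}$.

On $\mathcal K$ we use the conformal coordinate $s\in\mathbb R$, in which
$$|y|=r(s)=\cosh((m-1)s)^{1/(m-1)}$$
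and the metric is $r^2(ds^2+d\xi^2)$. On invariant functions the Jacobi operator is $r^{-2}\mathcal D$, where
$$\mathcal D=\partial_s^2+(m-2)\tanh((m-1)s)\,\partial_s+m(m-1)\operatorname{sech}^2((m-1)s).$$
The even solutions of $\mathcal Dw=0$ are the multiples of the dilation field $J=(k-rk')/\sqrt{1+k'^2}$. As $r\to\infty$,
$$\begin{aligned}&k=\log 2r+O(1/r),&&J=\log2r-1+O(1/r)&&(m=2),\\ &k=k_\infty+O(1/r),&&J=k_\infty+O(1/r)&&(m\ge3),\end{aligned}\tag{3}$$
with $k_\infty>0$. These expansions may be differentiated with $r\partial_r$.

Suppose that $\epsilon(t)$ satisfies (1) and that all derivatives of $\log\epsilon$ of positive order are bounded. Our parameter manifold consists of two copies of $\{\theta\ge\epsilon(t)\}\subset\mathbb R\times S^m$, the upper and lower halves, joined along $\theta=\epsilon$. Where $\theta\le2$ we use the coordinates $(t,s,\xi)$, with $\theta=\epsilon(t)r(s)$.

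For a positive function $B$, we write $f=\mathcal O(B)$ if, for every $\kappa>0$, the function $f$ and each of its derivatives is bounded by a constant times $e^{\kappa t}B$ for large $t$. Derivatives are taken in $(t,s,\xi)$ where $\theta\le2$, and in fixed charts of $\mathbb R\times S^m$ where $\theta\ge1$. For functions on the cylinder we use $\log\theta$ in place of $s$. The two conventions agree for $\theta\ge2\epsilon$. Note that $\mathcal O$ absorbs powers of $t$.

The next lemma is proved in Appendix B.

**Lemma 2.1.** *There exist such a function $\epsilon$ and a number $\delta\in(0,1/4]$ for which the following hold on $\{\theta\ge2\epsilon\}\subset\mathbb R\times S^m$.*

(a) *There is $v=\mathcal O(\epsilon)$ with $\theta^2L_0v=\mathcal O(\epsilon^{1+\delta})$ and*
$$v=\epsilon k(\theta/\epsilon)+\mathcal O(\epsilon^{4/3})\qquad\text{for }\epsilon^{2/3}\le\theta\le\epsilon^{1/3}.$$

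(b) *Let $a>1$ with $\gamma a\notin\{\gamma_\ell\}$. Suppose that $f=0$ for $\theta\le\epsilon^{3/4}$ and that $\theta^2f=\mathcal O(\epsilon^a)$. Then there are $w=\mathcal O(\epsilon^a)$ and $\beta(t)=\mathcal O(\epsilon^a)$ with $\theta^2(L_0w-f)=\mathcal O(\epsilon^{a+\delta})$ and*
$$w=\beta J+\mathcal O(\epsilon^{a+\delta})\qquad\text{for }\tfrac12\epsilon^{3/4}\le\theta\le\epsilon^{3/4}.$$

The lemma remains true if $\delta$ is decreased. We may therefore assume that $\gamma(1+j\delta)\notin\{\gamma_\ell\}$ for all integers $j\ge1$.

### 2.2

We first solve the equation $H=m$ to infinite order.

Consider a hypersurface parametrized as $(t,Y(t,p))$, where $Y\in\mathbb R^{m+1}$ and $p$ stands for the local coordinates other than $t$. Set
$$[Y]=\big(Y_t,\ \theta Y_{tt},\ Y_{tp};\ \theta^{-1}Y_p,\ \theta^{-1}Y_{pp}\big).$$
In the frame $\partial_t,\theta^{-1}\partial_p$, the metric and $\theta A$ are fixed smooth functions of $[Y]$, defined where $Y_p$ has rank $m$. In particular $\theta H=\Phi([Y])$ for a smooth function $\Phi$. If $Y'=\mathcal O(B)$, then $[Y']=\mathcal O(B/\theta)$.

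On the upper half put $Y_{\mathcal K}=(\epsilon k(\theta/\epsilon),\theta\xi)$ and
$$Y_0=\chi(\theta/\epsilon^{2/3})\,Y_{\mathcal K}+\big(1-\chi(\theta/\epsilon^{2/3})\big)(Y_C+v\nu_C).$$
Extend both to the lower half by reflection. In the coordinates $(t,s,\xi)$, the map $Y_{\mathcal K}$ is $\epsilon(t)$ times a fixed parametrization of $\mathcal K$. So the first three entries of $[Y_{\mathcal K}]$, and their derivatives, are $O(\theta)$. By Lemma 2.1(a),
$$\begin{aligned}Y_0-Y_C&=\mathcal O(\epsilon)&&\text{for }\theta\ge2\epsilon,\\ Y_0-Y_{\mathcal K}&=\mathcal O(\epsilon^{4/3})&&\text{for }\theta\le2\epsilon^{2/3}.\end{aligned}\tag{4}$$
Thus $[Y_0]$ stays in a compact subset of the domain of $\Phi$.

Let $\nu$ be the inner unit normal of the cross-section $Y_0(t,\cdot)$ in $\mathbb R^{m+1}$. Let $\mathcal H(w)$ be the mean curvature of $(t,Y_0+w\nu)$. We claim that
$$\theta^2(\mathcal H(0)-m)=\mathcal O(\epsilon^{1+\delta}).\tag{5}$$
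For $\theta\le2\epsilon^{2/3}$, the left side is $\mathcal O(\theta^2+\epsilon^{4/3})$, by (4) and the minimality of $\mathcal K$. For $\theta\ge2\epsilon^{2/3}$, Taylor's formula shows that it equals $\theta^2L_0v+\mathcal O(\epsilon^2/\theta)$. This proves (5).

Let $L_1$ be the linearization of $\mathcal H$ at $0$, so that $\theta L_1w=\Phi'([Y_0])[w\nu]$. For $w=\mathcal O(\epsilon^a)$ we have
$$\theta^2L_1w=\theta^2L_0w+\mathcal O(\epsilon^{a+1}/\theta)\qquad\text{for }\theta\ge2\epsilon,\tag{6}$$
$$\theta^2L_1w=\mathcal Dw+\mathcal O(\epsilon^a\theta)\qquad\text{for }\theta\le\epsilon^{2/3}.\tag{7}$$
Indeed, (6) holds because $[Y_0]-[Y_C]$ and $\nu-\nu_C$ are $\mathcal O(\epsilon/\theta)$. To get (7), discard the first three entries of $[Y_0]$ and of $[w\nu]$, which are $\mathcal O(\theta)$ and $\mathcal O(\epsilon^a)$ respectively.

**Lemma 2.2.** *Let $a>1$, $\gamma a\notin\{\gamma_\ell\}$ and $\theta^2f=\mathcal O(\epsilon^a)$. Then there is $w=\mathcal O(\epsilon^a)$ with $\theta^2(L_1w-f)=\mathcal O(\epsilon^{a+\delta})$.*

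**Proof.** Put $h=\epsilon^{3/4}$. For each $t$, solve $\mathcal Du=\theta^2f$ on $\{\theta\le2h\}$ with $u=u_s=0$ at $s=0$. The solution is even. For $s\ge0$ the first order coefficient of $\mathcal D$ is nonnegative, so
$$|u_s(s)|\le s\sup|\theta^2f|+C\int_0^se^{-s'}|u(s')|\,ds'.$$
Gronwall's inequality gives $|u|+|u_s|\le C(1+s)^2\sup|\theta^2f|$. Here $s\le Ct$, and $\partial_t$ commutes with $\mathcal D$. Hence $u=\mathcal O(\epsilon^a)$.

Let $w_1=\chi(\theta/h)u$ and $f_1=f-\theta^{-2}\mathcal Dw_1$. Then $f_1=0$ for $\theta\le h$, and $\theta^2f_1=\mathcal O(\epsilon^a)$. By (7),
$$\theta^2(L_1w_1-f+f_1)=\mathcal O(\epsilon^{a+3/4}).$$

Apply Lemma 2.1(b) to $f_1$, obtaining $\tilde w$ and $\beta$. Set
$$w_2=\chi(2\theta/h)\,\beta J+(1-\chi(2\theta/h))\,\tilde w .$$
For $\theta\le h$ we have $w_2=\beta J+\mathcal O(\epsilon^{a+\delta})$, so $\theta^2L_1w_2=\mathcal O(\epsilon^{a+\delta})$ by (7). For $\theta\ge h$ we have $w_2=\tilde w$, so $\theta^2(L_1w_2-f_1)=\mathcal O(\epsilon^{a+\delta})$ by (6). Take $w=w_1+w_2$. $\square$

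Suppose $w=\mathcal O(\epsilon^{1+\delta})$ and $w'=\mathcal O(\epsilon^a)$ with $a\ge1+\delta$. Taylor's formula and $\theta\ge\epsilon$ give
$$\theta^2\big(\mathcal H(w+w')-\mathcal H(w)-L_1w'\big)=\mathcal O(\epsilon^{a+1+\delta}/\theta)=\mathcal O(\epsilon^{a+\delta}).$$
Starting from (5) and using Lemma 2.2 repeatedly, we find $u_j=\mathcal O(\epsilon^{1+j\delta})$, $j\ge1$, such that
$$\theta^2\big(\mathcal H(u_1+\dots+u_j)-m\big)=\mathcal O(\epsilon^{1+(j+1)\delta}).$$

Choose $T_j\to\infty$ so fast that the derivatives of $\zeta_{T_j}u_j$ of order at most $j$ are bounded by $2^{-j}\epsilon^{1+(j-1)\delta}$. Put $u_*=\sum_j\zeta_{T_j}u_j$. Then $u_*-(u_1+\dots+u_j)=\mathcal O(\epsilon^{1+j\delta})$ for each $j$. Consequently
$$u_*=\mathcal O(\epsilon^{1+\delta}),\qquad \mathcal H(u_*)-m=\mathcal O(\epsilon^a)\quad\text{for every }a.\tag{8}$$

### 2.3

Let $M$ be the hypersurface $(t,Y)$, with $Y=Y_0+u_*\nu$ and $t$ large. Let $L=\Delta+|A|^2$ be its Jacobi operator, and set
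$$Z=\nabla t,\qquad W=\epsilon\,\theta^{-3}.$$

**Lemma 2.3.** *For large $T$, the hypersurface $M\cap\{t\ge T\}$ is a properly embedded copy of $S^m\times[0,\infty)$ with properties* (i)–(iii) *of Theorem 1.1. It has an embedded tubular neighborhood of width $c\,\epsilon(t)$ for some $c>0$, and $|\nabla^jA|\le C_j\theta^{-1-j}$. Moreover,*
$$|A|^2+\big|Z|A|^2\big|\le C(1+W),\qquad|\nabla Z|\le C.\tag{9}$$

**Proof.** For $\theta\le\epsilon^{2/3}$, the array $[Y]$ differs from that of the product $\mathbb R\times\epsilon\mathcal K$, with $\epsilon$ frozen, by $\mathcal O(\theta+\epsilon^{1+\delta}/\theta)$. For $\theta\ge\epsilon^{2/3}$, it differs from $[Y_C]$ by $\mathcal O(\epsilon/\theta)$. In both regions the difference and its derivatives tend to zero and are bounded by $C(\epsilon/\theta)^{1/2}$. This gives (i)–(iii) and the bounds on $\nabla^jA$.

On the two models, $\theta A$ and its derivatives are $O(\epsilon/\theta)$ and $O(\theta)$ respectively. On $M$ they are therefore bounded by $C(\theta+(\epsilon/\theta)^{1/2})$. Since $|Y_t|\le C\theta$, the field $Z$ is a combination of $\partial_t$ and $\partial_p$ with bounded coefficients. This proves the first bound in (9).

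If $\mathbf n$ is the unit normal of $M$, then $\nabla Z=(e_t\cdot\mathbf n)A$ and $|e_t\cdot\mathbf n|\le|Y_t|\le C\theta$. This proves the second bound.

We turn to embeddedness. The part $\theta\le3\epsilon$ of each cross-section is a small perturbation, at scale $\epsilon$, of a piece of $\epsilon\mathcal K$. On the upper half, $|y|$ is strictly increasing in $\theta$ for $2\epsilon\le\theta\le1$, and the part $\theta\ge1/2$ is $C^1$ close to $C_+$.

Also, $x\ge c\epsilon$ on the upper half for $\theta\ge2\epsilon$. Indeed, Lemma 2.1(a) gives $x\ge\epsilon k(\theta/\epsilon)-o(\epsilon)$ for $\theta\le\epsilon^{1/3}$, and $x\ge c\epsilon^{2/3}$ for larger $\theta$. Hence the cross-sections are embedded spheres.

Finally, rescale $M$ by $1/\epsilon$ about any sequence of its points with $t\to\infty$. By the above, a subsequence converges smoothly, with multiplicity one, to a translate of $\mathbb R\times\mathcal K$, to a hyperplane, or to two distinct parallel hyperplanes. This gives the tubular neighborhood. $\square$

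### 2.4

We now invert $L$. Integrals are over $M$, the symbol $\|\cdot\|$ denotes the $L^2$ norm, and $\varphi,\psi$ are invariant smooth functions with compact support in $\{t>T\}$.

Where $\theta\le2$, the metric is uniformly equivalent to $dt^2+\theta^2(ds^2+d\xi^2)$, and $\theta$ is comparable to $\epsilon e^{|s|}$. For $\lambda>0$ and $g$ vanishing for large $s$, Hardy's inequality reads
$$\int_0^\infty e^{\lambda s}g^2\,ds\le4\lambda^{-2}\int_0^\infty e^{\lambda s}g_s^2\,ds.$$
Applying it to $\chi(\theta)\varphi$ with $\lambda=m-1$, and also with $\lambda=m-2$ when $m\ge3$, we get
$$\int\big(\theta^{-1}+(m-2)\theta^{-2}\big)\varphi^2\le C\|\varphi\|_{H^1}^2.\tag{10}$$

The next lemma says that an approximate Jacobi field can concentrate on the neck only by oscillating in $t$.

**Lemma 2.4.** *For every $\eta>0$ there are $T$ and $C_\eta$ such that*
$$\int W\varphi^2\le\eta\|\varphi\|_{H^1}^2+C_\eta\int\big((Z\varphi)^2+\epsilon^2(L\varphi)^2\big).$$

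**Proof.** Where $\theta\ge1$ we have $W\le\epsilon$. Where $\theta\le1$, $W$ is comparable to $e^{-|s|}\theta^{-2}$. For $S\ge1$ it follows that
$$\int_{\{|s|\ge S,\ \theta\le1\}}W\varphi^2\le CSe^{-S}\Big(\|\varphi\|_{H^1}^2+\int_{\{|s|\le1\}}W\varphi^2\Big).$$
For $m\ge3$ this comes from (10). For $m=2$ it comes from
$$\varphi(t,s)^2\le2\int_0^1\varphi^2\,ds'+2s\int_0^s\varphi_s^2\,ds',\qquad s\ge1 .$$
It therefore suffices to estimate the integral over $\{|s|\le S\}$ for each fixed $S$.

Put $e(\varphi)=|\nabla\varphi|^2+(m-2)\theta^{-2}\varphi^2$, and define $e$ on $\mathcal K$ with $r$ in place of $\theta$. By (3), $\int_{\mathcal K}e(J)=\infty$. Choose $S'>S$ with
$$\int_{\mathcal K\cap\{|s|\le S\}}r^{-3}J^2<\eta\int_{\mathcal K\cap\{|s|\le S'\}}e(J).\tag{11}$$
Let $Q_S=\{\tau\le t\le\tau+\epsilon(\tau),\ |s|\le S\}$. We claim that for some $C$ and all $\tau\ge C$,
$$\int_{Q_S}W\varphi^2\le\eta\int_{Q_{S'}}e(\varphi)+C\int_{Q_{S'}}\big((Z\varphi)^2+\epsilon^2(L\varphi)^2\big).\tag{12}$$

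Suppose this fails with $C=i$ for some $\tau_i\ge i$ and $\varphi_i$. All terms scale alike, so we may rescale by $1/\epsilon(\tau_i)$ and normalize the left side to be $1$. The domains $Q_{S'}$ converge smoothly to $[0,1]\times(\mathcal K\cap\{|s|\le S'\})$. By Poincaré's inequality the $\varphi_i$ are bounded in $H^1$, so a subsequence converges weakly in $H^1$ and strongly in $L^2$.

The limit is an invariant Jacobi field independent of $t$, so it equals $cJ$ for a constant $c$. It satisfies
$$c^2\int_{\{|s|\le S\}}r^{-3}J^2=1,\qquad \eta c^2\int_{\{|s|\le S'\}}e(J)\le1,$$
contradicting (11). This proves (12).

Sum (12) over consecutive intervals in $t$ and use (10). Since $\eta$ is arbitrary, the lemma follows. $\square$

**Proposition 2.1.** *Let $N$ be sufficiently large, with $N\notin\{\gamma_\ell\}$. Then there are $T$ and $C$ such that*
$$\|e^{-Nt}\psi\|\le C\|e^{-Nt}L\psi\|.\tag{13}$$

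**Proof.** Write $\psi=e^{Nt}\varphi$ and
$$P\varphi:=e^{-Nt}L\psi=L\varphi+2NZ\varphi+q\varphi,\qquad q=N^2|Z|^2+N\operatorname{div}Z .$$
Put $\mathcal R=\|\varphi\|^2+\|P\varphi\|^2$.

*Step 1.* We show that $\|\varphi\|_{H^1}^2\le C_N\mathcal R$. In this step, constants without a subscript do not depend on $N$.

Integration by parts gives
$$\int\varphi P\varphi=-\|\nabla\varphi\|^2+\int(|A|^2+N^2|Z|^2)\varphi^2 .$$
By (9), it follows that $\|\varphi\|_{H^1}^2\le C\int W\varphi^2+C_N\mathcal R$. Apply Lemma 2.4 with a fixed small $\eta$, and take $T$ so large that $N\epsilon\le1$ for $t>T$. Substituting $L\varphi=P\varphi-2NZ\varphi-q\varphi$, we obtain
$$\|\varphi\|_{H^1}^2+\int W\varphi^2\le C\|Z\varphi\|^2+C_N\mathcal R.\tag{14}$$

Another integration by parts gives
$$\int L\varphi\,Z\varphi=\int\Big(\tfrac12(\operatorname{div}Z)|\nabla\varphi|^2-\nabla Z(\nabla\varphi,\nabla\varphi)-\tfrac12\operatorname{div}(|A|^2Z)\,\varphi^2\Big).$$
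By (9), its absolute value is at most $C$ times the left side of (14). Hence
$$2N\|Z\varphi\|^2=\int(P\varphi-q\varphi-L\varphi)Z\varphi\le C\|Z\varphi\|^2+C_N\mathcal R .$$
For $N\ge C$ this bounds $\|Z\varphi\|^2$ by $C_N\mathcal R$, and (14) completes the step.

*Step 2.* Fix $N$, and suppose that (13) fails for all $T$ and $C$. Then there are $\varphi_i$ supported in $\{t>i\}$ with $\|\varphi_i\|=1$ and $\|P\varphi_i\|\le1/i$. For $j\in\mathbb Z$ let
$$a_j=\int_{\{j\le t\le j+1\}}\varphi_i^2,\qquad b_j=\int_{\{j\le t\le j+1\}}\big(|\nabla\varphi_i|^2+\theta^{-1}\varphi_i^2+i^2(P\varphi_i)^2\big).$$
By Step 1 and (10), $\sum b_j\le C\sum a_j$. Therefore some index $l$ with $a_l>0$ satisfies
$$\sum_j(1+|j-l|)^{-2}b_j\le C'a_l,$$
with $C'$ independent of $i$. Translate by $-le_t$ and divide $\varphi_i$ by $\sqrt{a_l}$.

On the upper half, a subsequence converges on compact subsets of $C_+\setminus\{\theta=0\}$, weakly in $H^1$ and strongly in $L^2$. The term $\theta^{-1}\varphi_i^2$ prevents loss of mass near the axis, so the limit $\varphi$ is not zero. It satisfies
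$$\int_{\{|t|\le R\}}(|\nabla\varphi|^2+\varphi^2)\le CR^2\quad(R\ge1),\qquad\big((\partial_t+N)^2+\Delta_{S^m}+m\big)\varphi=0\quad(\theta>0).$$

The line $\{\theta=0\}$ has codimension $m\ge2$ in $C_+$, hence zero capacity. It is thus removable for solutions of locally finite energy. So the coefficient $\varphi_\ell(t)$ of $P_\ell$ in $\varphi$ solves
$$(\partial_t+N)^2\varphi_\ell=\gamma_\ell^2\varphi_\ell\qquad\text{on }\mathbb R,$$
with at most polynomial growth. None of the roots $-N\pm\gamma_\ell$ lies on the imaginary axis. Hence $\varphi=0$, a contradiction. $\square$

Let $f$ be invariant with $e^{Nt}f\in L^2(\{t>T\})$. By (13), the functional $e^{-Nt}L\psi\mapsto\int f\psi$ is well defined and bounded in $L^2$. The Riesz representation theorem gives an invariant function $Gf$, depending linearly on $f$, with
$$LGf=f\quad\text{in }\{t>T\},\qquad\|e^{Nt}Gf\|\le C\|e^{Nt}f\|.\tag{15}$$
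Invariant test functions suffice here, by averaging.

### 2.5

Let $d=n(\gamma+1)$, so that $\epsilon^{-n}\le e^{dt}$ for large $t$. Fix $N\ge3d+2$ and $T$ as in Proposition 2.1. For $z\in M$, let $|w|_{j,z}$ be the scale invariant $C^{j,1/2}$ norm on the geodesic ball of radius $c\,\epsilon(t(z))$ about $z$. Put
$$\|w\|_{j,b}=\sup_{t(z)\ge T+1}e^{bt(z)}|w|_{j,z}.$$

By Lemma 2.3, $M$ has bounded geometry at scale $\epsilon$, and its unit slabs in $t$ have bounded volume. So (15) and the interior Schauder estimates give, for $f$ supported in $\{t\ge T+2\}$,
$$\|Gf\|_{2,N-d}\le C\|f\|_{0,N+1}.$$

The normal graph of $w$ over $M$ has mean curvature $H_M+Lw+Q(w)$. Here $Q(0)=0$ and
$$|Q(w)-Q(w')|_{0,z}\le C\epsilon^{-3}\big(|w|_{2,z}+|w'|_{2,z}\big)|w-w'|_{2,z},$$
provided $|w|_{2,z}$ and $|w'|_{2,z}$ are small compared with $\epsilon$.

For large $T'$, consider the map
$$f\longmapsto-\zeta_{T'}\big(H_M-m+Q(Gf)\big)$$
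on invariant functions supported in $\{t\ge T'\}$ with $\|f\|_{0,N+1}\le1$. Since $2N-3d\ge N+2$, its Lipschitz constant is at most $Ce^{-T'}$. By (8), the image of $0$ tends to $0$ as $T'\to\infty$. So for large $T'$ the map has a fixed point $f$.

The normal graph $E$ of $w=Gf$ over $M\cap\{t\ge T'+2\}$ has $H\equiv m$, and is smooth by elliptic regularity. We have $|w|_{2,z}\le Ce^{-2dt}\le C\epsilon^{2n}$. By Lemma 2.3, $E$ is properly embedded if $T'$ is large, and it inherits (i)–(iii) from $M$. The convergence is smooth, again by elliptic regularity. This proves Theorem 1.1. $\square$

## 3 Proof of Theorem 1.2 and Corollary 1.1

We use the classical height estimate; see [12], [11], [6].

*A compact connected embedded hypersurface with constant $H\ne0$, whose boundary is nonempty and lies in a hyperplane, stays within distance $2n/|H|$ of that hyperplane.*

Its proof is the same in all dimensions. By moving planes, the part above half the maximal height is a graph. On that graph, with height $h$ measured from its boundary and upward normal component $\nu_h$, the function $|H|h/n-\nu_h$ is subharmonic and is nonpositive on the boundary.

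Cutting by transverse hyperplanes gives the following consequence. A compact connected embedded $\Sigma$ with constant $H\neq0$ and nonempty boundary lies within distance $2n/|H|$ of the convex hull of $\partial\Sigma$.

**Proof of Theorem 1.2.** Choose $R_j\to\infty$ with $|E\cap B_{3R_j}|=o(R_j^2)$. By the monotonicity formula, $|E\cap B_1(z)|\ge c>0$ for $z\in E$ far from $\partial E$. Hence $E\cap(B_{2R_j}\setminus B_{R_j})$ is covered by $o(R_j^2)$ balls of radius $2$.

Averaging over radii, we find $\lambda_j\in(R_j,2R_j)$ such that $\partial B_{\lambda_j}$ is transverse to $E$ and meets only $o(R_j)$ of these balls. Every component of $E\cap\partial B_{\lambda_j}$ then has diameter $o(R_j)$.

The group $H_{n-1}(E;\mathbb Z_2)=\mathbb Z_2$ is generated by $\partial E$, which is homologous to $E\cap\partial B_{\lambda_j}$. So one component $\Gamma_j$ of this intersection bounds, together with $\partial E$, a compact connected region $\Sigma_j\subset E$. Each point of $E$ lies in $\Sigma_j$ for large $j$.

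After passing to a subsequence, $\Gamma_j/\lambda_j$ converges to a single unit vector $e$. Apply the convex hull estimate to $\Sigma_j$ and let $j\to\infty$. It follows that $E$ lies within distance $2n/|H|$ of $\operatorname{conv}(\partial E)+[0,\infty)e$. $\square$

**Proof of Corollary 1.1.** By Theorem 1.2, each end lies in a solid half-cylinder. Suppose that there is only one end, or that there are two whose directions are not opposite. Then some linear function is proper and bounded below on $M$. Its regular sublevel sets have compact components of arbitrarily large height, contradicting the height estimate.

So $M$ has at least two ends, and if it has exactly two, it lies in a solid cylinder. By the reflection theorem of [6, §2], whose proof is independent of the dimension, a connected properly embedded hypersurface without boundary, with nonzero constant mean curvature and contained in a solid cylinder, is rotational. Hence $M$ is a Delaunay hypersurface. $\square$

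## 4 Appendix A. The Jacobi operator of the cylinder

Given $b>0$, define right inverses of $\partial_t^2-\gamma_\ell^2$ by
$$S_\ell g(t)=\begin{cases}\displaystyle\int_t^\infty\frac{\sinh(\gamma_\ell(t'-t))}{\gamma_\ell}\,g(t')\,dt',&\gamma_\ell^2<b^2,\\[3mm]\displaystyle-\frac1{2\gamma_\ell}\int_{\mathbb R}e^{-\gamma_\ell|t-t'|}g(t')\,dt',&\gamma_\ell^2\ge b^2.\end{cases}\tag{16}$$
For $\ell=0$ the kernel is trigonometric, and for $\ell=1$ it is $t'-t$.

**Lemma 4.1.** *Let $e^{-ct}\le h(t)\le1$ for some $c>0$. Let $f$ be smooth and zonal on $\mathbb R\times S^m$, vanishing for $t\le T$ and for $\theta\le h(t)$, with $\theta^2f=\mathcal O(e^{-bt})$. Then the solution of $L_0u=f$ given on each mode by (16) is smooth and satisfies*
$$u=\mathcal O(e^{-bt}),\qquad u-u(t,0)=\mathcal O(e^{-bt}\theta^2)\quad\text{for }\theta\le h(t).$$

**Proof.** Let $b'<b$ be close to $b$. Then
$$|(i\lambda-b')^2-\gamma_\ell^2|\ge c'(1+\lambda^2+\ell^2)\qquad\text{for all real }\lambda .$$
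So $L_0:e^{-b't}H^1\to e^{-b't}H^{-1}$ is an isomorphism on zonal functions. Its inverse commutes with $\partial_t$ and is given by (16), independently of $b'$.

Take $p>m/2$ close to $m/2$. Then $\|\partial_t^jf(t)\|_{L^p(S^m)}\le C_je^{-b''t}$ for some $b''>b'$ and all $j$. Since $L^p(S^m)\subset H^{-1}(S^m)$, we obtain $\|\partial_t^ju(t)\|_{L^2(S^m)}\le C_je^{-b't}$.

Now apply the $W^{2,q}$ estimates finitely many times to the equations
$$\Delta_{S^m}\partial_t^ju=\partial_t^j(f-u_{tt}-mu).$$
This gives the same bound in $W^{2,p}(S^m)$, and hence in $L^\infty$.

The remaining estimates for $\theta\le2$ follow from
$$\sin^{m-1}\theta\ u_\theta=\int_0^\theta(f-u_{tt}-mu)\sin^{m-1}\theta'\,d\theta'$$
and its derivatives. For $\theta\ge1$ they follow from interior regularity. Since $b'$ is arbitrarily close to $b$, the lemma is proved. $\square$

## 5 Appendix B. Proof of Lemma 2.1

**The case $m\ge3$.** Take $\epsilon=e^{-\gamma t}$, $\delta=1/4$ and $v=k_\infty\epsilon P_2$. Then $L_0v=0$, and (a) follows from (3). For (b), cut off $f$ in $t$, let $w$ be the solution given by Lemma 4.1, and put $\beta=w(t,0)/k_\infty$.

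**The case $m=2$.** Now $\gamma=2$ and the catenoid grows logarithmically. The neck size has to be found from a nonlocal equation.

*Step 1. Logarithmic solutions.* Let $\sigma\in(0,1/4)$ be a small constant, to be fixed in Step 2. Put $\rho=e^{-\sigma t}$, and choose $T_0\ge1$ with $\rho(T_0)\le1/2$. For $\theta>0$ define
$$\Lambda=\chi(\theta/\rho)\log(\theta/\rho),\qquad\mu=-(\partial_\theta^2+\theta^{-1}\partial_\theta)\Lambda .$$
Then $\mu=\rho^{-2}\mu_0(\theta/\rho)$ for a fixed $\mu_0$ supported in $[1,2]$, and $\int\mu\,\theta\,d\theta=1$.

Let $\beta(t)=\mathcal O(e^{-bt})$ vanish for $t\le T_0$, where $b\ge2$. Let $U\beta$ be the solution of $L_0u=\beta\mu$ given by Lemma 4.1.

When $b=2$ we consider only $\beta$ with $e^{2t}\beta$ integrable, and we define $S_2$ by the *first* formula in (16). This changes $U\beta$ by a multiple of $e^{-2t}P_2$, so the conclusions of Lemma 4.1 still hold.

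Put $V\beta=\beta\Lambda+U\beta$ and $K\beta=(U\beta)(t,0)$. For $\theta\ge e^{-3t}$, the function $L_0(\beta\Lambda)+\beta\mu$ is $\mathcal O(e^{-bt})$, and it vanishes for $\theta\ge2\rho$. So for $\theta\ge e^{-3t}$,
$$\begin{gathered}V\beta=\mathcal O(e^{-bt}),\qquad\theta^2L_0V\beta=\mathcal O(\rho^2e^{-bt}),\\ V\beta=\beta\log(\theta/\rho)+K\beta+\mathcal O(e^{-bt}\theta^2)\quad\text{if }\theta\le\rho .\end{gathered}\tag{17}$$

*Step 2. Estimates for $K$.* We have
$$K\beta=\sum_\ell S_\ell(c_\ell\beta),\qquad c_\ell(t)=(\ell+\tfrac12)\int_0^\pi\mu P_\ell\sin\theta\,d\theta .$$
For all $j\ge0$, with constants independent of $\sigma$,
$$|c_\ell^{(j)}|\le C_j\frac{\ell+1}{(1+\rho\ell)^2},\qquad|(c_\ell-\ell-\tfrac12)^{(j)}|\le C_j\rho^2(\ell+1)^3.\tag{18}$$
The first bound follows from $|P_\ell|\le1$, $\|\partial_t^j\mu\|_{L^1}\le C_j$ and $\|\Delta_{S^2}\partial_t^j\mu\|_{L^1}\le C_j\rho^{-2}$. The second follows from $|P_\ell\sin\theta-\theta|\le C(\ell+1)^2\theta^3$.

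Consider the weights
$$\omega=e^{-bt}\quad(b>2,\ b\notin\{\gamma_\ell\})\qquad\text{and}\qquad\omega=t^{-29/16}e^{-2t}\quad(b=2),$$
and write $\|\beta\|_\omega=\sup|\beta|/\omega$. We claim that if $\sigma$ is a sufficiently small absolute constant, then for $t\ge T_0$,
$$|(K\beta)^{(j)}|\le\omega\Big((t+C)\|\beta^{(j)}\|_\omega+C_j\,t\sum_{i<j}\|\beta^{(i)}\|_\omega\Big).\tag{19}$$

Take $j=0$ first. The logarithmic derivative in $t$ of $\omega(1+\rho\ell)^{-2}$ is at most $b+3$ in absolute value. So the modes with $\gamma_\ell>2(b+3)$ contribute at most
$$C\,\omega\|\beta\|_\omega\sum_{\ell\ge1}\frac1{\ell(1+\rho\ell)^2}\le C_*(\sigma t+1)\,\omega\|\beta\|_\omega ,$$
where $C_*$ is absolute.

Each of the finitely many other modes contributes at most $C\omega\|\beta\|_\omega$, except for $\ell=2$ when $b=2$. That mode contributes at most
$$\frac14\|\beta\|_\omega\int_t^\infty e^{2(t'-t)}\big(\tfrac52+C\rho(t')^2\big)\omega(t')\,dt'\le\big(\tfrac{10}{13}t+C\big)\omega\|\beta\|_\omega .$$
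Fix $\sigma$ with $C_*\sigma\le3/13$. This gives (19) for $j=0$. The case $j\ge1$ follows from the Leibniz rule and (18), since $S_\ell$ commutes with $\partial_t$. For the first family of weights, the constants are locally uniform in $b$.

*Step 3. The neck size.* Take $b=2$. Let $\epsilon_0$ be smooth, vanish for $t\le T_0$, and equal $t^{-21/16}e^{-2t}$ for large $t$. Thus $\omega=t^{-1/2}\epsilon_0$ for large $t$.

The modes $\ell=0,1$ contribute $O(\epsilon_0)$ to $K\epsilon_0$. Direct integration gives
$$S_2(c_2\epsilon_0)=\tfrac58e^{-2t}\int_t^\infty\lambda^{-21/16}\,d\lambda+O(\epsilon_0)=(2t+O(1))\epsilon_0 .$$
For $\ell\ge3$, the identity $S_\ell g=\gamma_\ell^{-2}(S_\ell g''-g)$ gives
$$S_\ell(c_\ell\epsilon_0)=-\gamma_\ell^{-2}c_\ell\epsilon_0+O(\ell^{-3}\epsilon_0).$$
Splitting the sum at $\ell=1/\rho$ and using (18), we find $\sum_{\ell\ge3}\gamma_\ell^{-2}c_\ell=\sigma t+O(1)$.

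The same bounds hold for the derivatives of all these error terms. Hence
$$R:=K\epsilon_0-(2-\sigma)t\,\epsilon_0$$
and all its derivatives are $O(\epsilon_0)$.

We now solve, for large $t$,
$$K\epsilon=\epsilon\log(2\rho/\epsilon).\tag{20}$$
With $\epsilon=\epsilon_0+\beta$, it suffices to solve
$$\beta=\frac{\zeta_T}{(2-\sigma)t}\left(K\beta+R-(\epsilon_0+\beta)\log\frac{2t^{21/16}}{1+\beta/\epsilon_0}\right).$$
Consider functions supported in $\{t\ge T\}$ with $\|\beta\|_\omega\le1$. By (19), the term containing $K$ has operator norm at most $4/7+C/T$. The other terms have norm $O(T^{-1/2}\log T)$ and Lipschitz constant $O(T^{-1}\log T)$. So for large $T$ the right side maps this ball to itself and contracts with constant $2/3$.

The iterates $\beta_i$ starting from $0$ are smooth. Once their derivatives of order less than $j$ are bounded in $\|\cdot\|_\omega$, (19) gives
$$\|\beta_{i+1}^{(j)}\|_\omega\le\tfrac23\|\beta_i^{(j)}\|_\omega+C_j .$$
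By induction on $j$, the fixed point is smooth and all its derivatives are $O(t^{-1/2}\epsilon_0)$. Thus $\epsilon$ satisfies (1), and the derivatives of $\log\epsilon$ are bounded.

Set $v=V\epsilon$ and $\delta=\sigma$, so that $\rho^2=\mathcal O(\epsilon^\delta)$. By (17) and (20),
$$v=\epsilon\log(2\theta/\epsilon)+\mathcal O(\epsilon\theta^2)\qquad\text{for }2\epsilon\le\theta\le\rho .$$
Since $\epsilon^{1/3}\le\rho$ for large $t$, part (a) follows from (3) and (17).

*Step 4. Proof of* (b). Cut off $f$ in $t$. Let $u$ solve $L_0u=f$ as in Lemma 4.1, with $b=2a$, and put $\alpha=u(t,0)$. Consider the equation
$$\beta=\zeta_T\,\frac{\alpha+K\beta}{\log(2\rho/\epsilon)-1}.$$
The denominator is $(2-\sigma)t+O(\log t)$. By (19), for large $T$ the right side is a contraction in each weight $e^{-b't}$ with $b'<2a$ close to $2a$, and the same $T$ works for all these $b'$. Estimating derivatives as in Step 3, we obtain a solution $\beta=\mathcal O(\epsilon^a)$.

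Let $w=u+V\beta$. By (17), $w=\mathcal O(\epsilon^a)$ and $\theta^2(L_0w-f)=\mathcal O(\epsilon^{a+\delta})$. For $\frac12\epsilon^{3/4}\le\theta\le\epsilon^{3/4}$ and large $t$,
$$w=\beta\big(\log(2\theta/\epsilon)-1\big)+\mathcal O(\epsilon^a\theta^2)=\beta J+\mathcal O(\epsilon^{a+1/4})$$
by (3). This proves (b). $\square$
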